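\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\setlist[enumerate]{label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\ii{\mathrm i}
\newcommand\ee{\mathrm e}
\newcommand\eps{\varepsilon}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator\sech{sech}

\title[Discretely self-similar blowup]{Discretely self-similar blowup for slightly supercritical nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
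In every dimension $d\ge2$ and for every power slightly above the mass critical one, we construct a radial finite energy solution of $\ii\partial_tu+\Delta u+|u|^{p-1}u=0$ which is discretely self-similar but not self-similar. It describes the singularity of solutions with smooth compactly supported data. Hence blowup at the self-similar rate need not be asymptotically self-similar. In similarity variables, the solution is a ground state surrounded by a ring which oscillates at a different frequency. The ratio of the two frequencies is selected by the equality of two tunnelling exponents.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The intercritical problem}
This paper concerns the singularities of the focusing equation
\begin{equation}\label{NLS}
\ii\partial_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad x\in\R^d .
\end{equation}

\noindent\emph{-- Scaling.} Let
\[
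\alpha=\frac2{p-1},\qquad s=\frac d2-\alpha .
\]
The symmetry $u\mapsto\lambda^\alpha u(\lambda^2t,\lambda x)$ preserves the $\dot H^s$ norm. We assume $0<s<1$. The limit $s\downarrow0$ is the limit $p\downarrow p_*=1+\frac4d$.

\medskip

\noindent\emph{-- Cauchy theory.} Data in $H^1$ generate unique maximal solutions, which conserve the mass and the energy $E(u)=\frac12\|\nabla u\|_{L^2}^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}$. If $u$ blows up at time $T$, then $\|\nabla u(t)\|_{L^2}\ge c(T-t)^{-\frac{1-s}2}$; see \cite{Caz}. The blowup is of \emph{type I} if the reverse inequality also holds.

\medskip

\noindent\emph{-- Ground states.} We denote by $Q$ and $W$ the positive symmetric $H^1$ solutions of
\[
\Delta Q-Q+Q^{p_*}=0\ \text{ on }\R^d,\qquad W''-W+W^{p_*}=0\ \text{ on }\R .
\]

\subsection{Description of type I blowup}
\mbox{}

\noindent\emph{-- Self-similar solutions.} For small $s$, Merle, Rapha\"el and Szeftel \cite{MRS} found an open set of type I solutions. Bahri, Martel and Rapha\"el \cite{BMR} constructed the finite energy self-similar profile near $Q$ predicted in \cite{SS}, and Li \cite{Li1,Li2} proved its asymptotic stability for $d\le10$. Profiles for $d=p=3$ were obtained with computer assistance in \cite{DF,DS}. Profiles with rings or several peaks are studied in \cite{Budd,CK,RK}. There are also collapsing rings which are not of type I \cite{FGW,MRSring}.

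\medskip

\noindent\emph{-- Rate versus profile.} A classification of singularities must decide whether the self-similar rate forces convergence to a self-similar profile. For the semilinear heat equation \cite{GK} and the one dimensional wave equation \cite{MZ}, this step rests on a Lyapunov functional in similarity variables. The simplest obstruction is a periodic orbit in these variables, that is, a \emph{discretely} self-similar solution. Such solutions exist in gravitational collapse \cite{RT}, for a model of wave maps type \cite{GHW}, and for energy supercritical defocusing wave equations \cite{CIP}. To our knowledge, none was known for \eqref{NLS}.

\subsection{Statement of the results}
We show that the rate does not determine a profile. Given $b>0$, the similarity variables are
\begin{equation}\label{var}
u(t,x)=\lambda^{-\alpha}\ee^{-\ii b|y|^2/4}P(\tau,y),\quad
\lambda=\sqrt{-2bt},\quad y=\frac x\lambda,\quad\tau=-\frac{\log\lambda}b .
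\end{equation}
Set
\[
z_*=\sqrt{\frac{d-1}{2d}},\qquad k_*=\sqrt{\frac{d+1}{2d}},\qquad
q_*=\frac12+\frac1\pi\Big(\arcsin\frac1d-\sqrt{1-d^{-2}}\Big).
\]

\begin{theorem}[A finite energy discretely self-similar solution]\label{th1}
Let $d\ge2$. For every sufficiently small $s>0$, there exist $b>0$, $q\in(0,\frac12)$ and a function $\Phi(\theta,y)$, $2\pi$-periodic in $\theta$ and radial in $y$, such that $P=\ee^{\ii q\tau}\Phi((1-q)\tau,y)$ defines by \eqref{var} a solution of \eqref{NLS} satisfying
\[
u_*\in\mathcal C\big((-\infty,0);\dot H^1\cap L^{p+1}\big),\qquad E(u_*)=0 .
\]
It has the following properties.
\begin{enumerate}
\item[\rm 1.]\emph{Discrete self-similarity:} $\mathcal Su_*=u_*$, where
\[
(\mathcal Su)(t,x)=\ee^{-\frac{2\pi\ii q}{1-q}}\Lambda^\alpha u(\Lambda^2t,\Lambda x),\qquad\Lambda=\ee^{-\frac{2\pi b}{1-q}} .
\]
\item[\rm 2.]\emph{No fixed shape:} there are no $\rho_0$, $L(t)>0$ and $x(t)\in\R^d$ such that $|u_*(t,x)|=L(t)^{-\alpha}\rho_0\big((x-x(t))/L(t)\big)$ for all $t<0$.
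\item[\rm 3.]\emph{Laws for the parameters:} $q\to q_*$ and $b|\log s|\to\pi q_*$ as $s\downarrow0$.
\item[\rm 4.]\emph{Ground state and ring:} there is a radius $R$ with $bR\to2z_*$ such that, as $s\downarrow0$, in $L^2_{\rm loc}$ and uniformly in $\theta$,
\[
\Phi(\theta,\cdot)\to q_*^{\frac d4}Q(\sqrt{q_*}\,\cdot),\qquad
\ee^{-\ii\theta}\Phi(\theta,R+\cdot)\to k_*^{\frac d2}W(k_*\,\cdot).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Type I blowup without a profile]\label{th2}
In the setting of Theorem~\ref{th1}, there is a radial solution $u\in\mathcal C([-1,0);H^1)$ of \eqref{NLS}, with $u(-1)\in\mathcal C_c^\infty(\R^d)$, such that as $t\uparrow0$,
\[
c|t|^{-\frac{1-s}2}\le\|\nabla u(t)\|_{L^2}\le C|t|^{-\frac{1-s}2},\qquad
\|\nabla(u-u_*)(t)\|_{L^2}=o\big(|t|^{-\frac{1-s}2}\big).
\]
For no choice of $L(t)>0$ and $x(t)\in\R^d$ does $L(t)^\alpha|u(t,x(t)+L(t)\,\cdot)|$ converge in $L^{p+1}$ to a non zero limit as $t\uparrow0$.
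\end{theorem}

\noindent\textbf{Comments on Theorems~\ref{th1} and \ref{th2}.}

\medskip

\noindent\emph{1. No Lyapunov functional.} Modulo the phase, $P$ is a non constant periodic orbit of the renormalized flow. So no phase invariant functional on $\dot H^1\cap L^{p+1}$ decreases strictly along all the orbits which are not self-similar. Moreover, a complete list of the self-similar profiles would not classify type I blowup, even for radial data and small $s$.

\medskip

\noindent\emph{2. The mechanism.} In the variables \eqref{var}, a localized bump gains mass at the rate $2bs$ and loses mass by tunnelling. For the ground state, the balance between the two gives the law $s\sim Cb^{-1}\ee^{-\pi/b}$ of \cite{BMR,SS}. A ring is closer to the end of the barrier, so it reaches the same balance at a higher frequency. We show that the two bumps can be superposed, because the harmonics created by their interaction carry much less flux than $s$.

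\medskip

\noindent\emph{3. Spectral input.} For $d\ge4$ we use a recent theorem of Kim \cite{Kim} on embedded eigenvalues (Lemma~\ref{le:core}). For $d=2,3$ we prove directly the case that we need.

\medskip

We do not treat $d=1$, where the ring has no analogue, nor values of $s$ which are not small. We expect $u_*$ to be unstable, but we do not prove this.

\subsection{Outline of the proof}
\mbox{}

\noindent{\bf step 1.} Harmonics. Let $r=|y|$, $z=br/2$ and $H=-\Delta-z^2$. Equation \eqref{NLS} becomes
\[
\ii\partial_\tau P=(H+\ii bs)P-f(P).
\]
Let $\nu=1-q$ and $\omega_n=q+n\nu$, so that $\omega_0=q$ and $\omega_1=1$. For $P=\ee^{\ii q\tau}\Phi(\nu\tau)$ with $\Phi=\sum_n\Phi_n\ee^{\ii n\theta}$, we have to solve
\[
(H+\omega_n+\ii bs)\Phi_n=f(\Phi)_n,\qquad n\in\mathbb Z,
\]
with outgoing conditions at infinity. The outgoing resolvents are studied in Section~\ref{S:lin}.

\medskip

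\noindent{\bf step 2.} The free parameters. For $\omega>0$, define the tunnelling exponents
\[
S_\omega(z)=2\int_0^z(\omega-\zeta^2)_+^{\frac12}d\zeta,\qquad T_\omega(z)=S_\omega(\infty)-S_\omega(z).
\]
Then $T_q(0)=\pi q/2$ and $T_*:=T_1(z_*)=\pi q_*/2$. Given $s$ and a small $\delta>0$, we let $(t_0,t_1,z_R)$ vary in the cube $[1-\delta,1+\delta]^2\times[z_*-\delta,z_*+\delta]$, and we set
\begin{equation}\label{par}
b=\frac{2T_1(z_R)}{t_1|\log s|},\quad q=\frac{2t_0T_1(z_R)}{\pi t_1},\quad R=\frac{2z_R}b,\quad k=\sqrt{1-z_R^2}.
\end{equation}
Thus $q=q_*+O(\delta)$, $\sqrt s=\ee^{-(T_*+O(\delta))/b}$, and
\[
\beta_0:=\ee^{-T_q(0)/b}=s^{t_0/2},\qquad\beta_1:=\ee^{-T_1(z_R)/b}=s^{t_1/2}.
\]
The number $q_*$ decreases with $d$, from $0.3910\ldots$ for $d=2$ and $0.3080\ldots$ for $d=3$ to the limit $\frac12-\frac1\pi$. Hence
\begin{equation}\label{num}
0.18<q_*<0.4,\qquad q_*<z_*^2\ \text{ if }d\ge3,\qquad0<q_*-z_*^2<(0.38)^2\ \text{ if }d=2 .
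\end{equation}

\noindent{\bf step 3.} Two bumps and the matching. In Section~\ref{S:bumps}, we place a ground state in the harmonic $0$ and a ring in the harmonic $1$. In Section~\ref{S:mod}, we correct their sum to a solution modulo three Lagrange multipliers, using exponential weights which depend on the harmonic. In Section~\ref{S:match}, the balance of forces on the ring and two conservation laws give the signs of the multipliers on the faces of the cube. As in \cite{BMR}, Brouwer's theorem then fixes the parameters. The two theorems are deduced in Section~\ref{S:H1}.

\subsection*{Notation}
In Sections \ref{S:lin}--\ref{S:match}, functions on $\R^d$ are radial, $\ip gh=\int_0^\infty g\bar h\,r^{d-1}dr$, and $x$ denotes a variable on the line, usually $r-R$. We call $r^{(d-1)/2}g$ the \emph{reduced form} of $g$. We fix
\[
\sigma=\min\Big(1,\frac4d\Big),\qquad\varsigma=\frac1{2d},\qquad\vartheta=\frac\varsigma{100},\qquad\gamma=\frac4{5d}.
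\]
We choose a small $\eta>0$, then $\delta$ small depending on $\eta$, and finally we let $s\to0$. We set $\eps=\ee^{-\eta/b}$. The notation $F\preceq G$ means $F\le\ee^{o(1/b)}G$, and $F\approx G$ means $F\preceq G\preceq F$. In particular, powers of $b$ are $\approx1$. All estimates are uniform on the cube.

\section{Outgoing solutions of the linear equation}\label{S:lin}

By Mehler's formula (see \cite{Car}), the kernel of $\ee^{-\ii\tau H}$ has modulus $(b/4\pi\sinh b\tau)^{d/2}$ for $\tau>0$. Interpolation gives
\[
\|\ee^{-\ii\tau H}\|_{L^{(p+1)/p}\to L^{p+1}}\le C(b/\sinh b\tau)^{\frac d2-\frac d{p+1}},
\]
and the exponent is close to $\frac d{d+2}\in(0,1)$. As in \cite{Li1}, this decay extends the resolvent across the real axis. For $\omega\in\R$ and $0\le s'\le s$, let
\[
\mathcal R_{s'}(\omega)=\ii\int_0^\infty\ee^{-\ii\tau(H+\omega+\ii bs')}d\tau,\qquad\mathcal R=\mathcal R_0 .
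\]
Then, uniformly in $\omega$,
\begin{equation}\label{res}
\|\partial_{s'}^j\mathcal R_{s'}(\omega)\|_{L^{(p+1)/p}\to L^{p+1}}\le C/b,\qquad j=0,1,2,
\end{equation}
and
\begin{equation}\label{left}
\mathcal R_{s'}(\omega)(H+\omega+\ii bs')v=v\quad\text{for compactly supported }v\in H^2 .
\end{equation}
For $j=0,1$, let
\[
\cX^j=L^{p+1}(\R^d;H^j(\T)),\qquad\cY^j=L^{\frac{p+1}p}(\R^d;H^j(\T)),
\]
and define $(\cG_{s'}F)_n=\mathcal R_{s'}(\omega_n)F_n$. Since $\frac{p+1}p\le2\le p+1$, Minkowski's inequality and \eqref{res} give
\begin{equation}\label{G}
\|\cG_{s'}\|_{\cY^j\to\cX^j}\le C/b,\qquad\|\cG_s-\cG_0\|_{\cY^j\to\cX^j}\le Cs/b .
\end{equation}
Fix $a_0\in(\frac{d-2}2,\frac d{p_*+1})$. Let $\varpi=r^{-a_0}$ for $r\le1$ and $\varpi=r^{-d/2}$ for $r\ge1$. Note that $\varpi\in L^{p+1}$.

\begin{lemma}\label{le:green}
Fix $c_0>0$ and let $b$ be small.
\begin{enumerate}
\item\emph{Kernel.} There is a solution $O_\omega$ of $(H+\omega)O_\omega=0$ on $r>0$ such that $E_\omega=\Im O_\omega$ is regular at $0$ and $\mathcal R(\omega)$ has the kernel $E_\omega(\min(r,r'))O_\omega(\max(r,r'))$. Consequently,
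\begin{equation}\label{flux}
\Im\ip{\mathcal R(\omega)F}F=|\ip F{E_\omega}|^2,\qquad\mathcal R(\omega)F=\ip F{E_\omega}O_\omega+\Gamma_\omega F,
\end{equation}
where $\Gamma_\omega$ has the kernel $\mathbf 1_{r'>r}\big(E_\omega(r)O_\omega(r')-O_\omega(r)E_\omega(r')\big)$.
\item\emph{Oscillatory regime.} If $\omega\le-c_0$, the reduced kernel of $\mathcal R(\omega)$ is $O(|\omega|^{-\frac12})$ on $\{z\le1\}$, and the reduced forms of $E_\omega,O_\omega$ are $O(|\omega|^{-\frac14})$ on $\{r\ge|\omega|^{-\frac12},\,z\le1\}$. If $\omega>0$, they are $O(1)$ on $\{\sqrt\omega+c_0\le z\le1\}$.
\item\emph{Coercive regime.} If $F$ is supported in $\{z\le z_1\}$, with $z_1\le1$ and $\sqrt\omega\ge z_1+c_0$, then
\[
\|\mathcal R(\omega)F\|_{L^2(z\le z_1)}\le(C\omega^{-1}+\ee^{-c/b})\|F\|_{L^2}.
\]
\item\emph{Tunnelling.} If $c_0\le\omega\le2$, then $0<E_\omega\approx\ee^{-T_\omega/b}$ on $\{z\le\sqrt\omega\}$. Moreover $|E_\omega|\preceq\varpi\ee^{-T_\omega/b}$ everywhere, $|O_\omega|\preceq\varpi\ee^{T_\omega/b}$ for $r\ge1$, and the kernel of $\mathcal R(\omega)$ is
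\begin{equation}\label{agmon}
\preceq\varpi(r)\varpi(r')\,\ee^{-|S_\omega(z)-S_\omega(z')|/b}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In reduced form, the equation is
\[
U''+\Big(z^2-\omega-\frac{(d-1)(d-3)}{4r^2}\Big)U=0 .
\]
Let $K=\sqrt{z^2-\omega}$. The Liouville--Green theorem \cite[Chapter 6]{Olver} gives a solution with $(U,U')\sim(K^{-\frac12},\ii K^{\frac12})\ee^{\ii\int K}$ at infinity. For $\omega\le2$, the relative error is $O(b)$ on $\{z\ge\sqrt{\omega_+}+c_0\}$. Since $\Im(\bar UU')=1$, the real and imaginary parts of $U$ are independent. After multiplication by a constant of modulus one, $\Im U$ is therefore the regular solution, and $(\Im U)'U-(\Im U)U'=1$. As $\mathcal R(\omega)=(H+\omega-\ii0)^{-1}$, the Weyl--Titchmarsh formula gives (i).

For (ii), let $\omega\le-c_0$. The logarithmic derivative of $|U'|^2/K+K|U|^2$ is bounded by $|K'|/K+C/(Kr^2)$, which has a bounded integral on $\{r\ge|\omega|^{-\frac12},z\le1\}$. For $r\le|\omega|^{-\frac12}$, we rescale $r$ by $|\omega|^{\frac12}$. The regular solution is then $O(r^{\frac{d-1}2})$, and any solution is $O(r^{\frac{3-d}2})$, with a logarithm if $d=2$. This gives the bound on the kernel. The case $\omega>0$ is contained in the first paragraph.

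For (iii), solve $(H+\omega)v=F$ on $\{z<z_1+c_0/2\}$ with a Dirichlet condition. There $\omega-z^2\ge c\omega$, so $\|v\|_{L^2}\le C\omega^{-1}\|F\|_{L^2}$. By Agmon's estimate, $v$ is $O(\ee^{-c/b}\|F\|_{L^2})$ in $H^1(z\ge z_1+c_0/4)$. Let $\psi$ be a cutoff which goes from $1$ to $0$ in this last region. By \eqref{left}, $\mathcal R(\omega)F=\psi v+\mathcal R(\omega)[\Delta,\psi]v$, and we conclude by \eqref{res}.

For (iv), fix a small $c>0$ and apply Gronwall's lemma to $|U'|^2+((\omega-z^2)_++c)|U|^2$. Between two points of $\{r\ge1,\,z\le\sqrt\omega+c\}$, the size of $(U,U')$ changes at most by the factor
\[
C_c\exp\big((|S_\omega(z)-S_\omega(z')|+C\sqrt c)/b\big).
\]
Since $c$ is arbitrary, this proves the bound on $O_\omega$. For $r\le1$, we get $|O_\omega|\preceq r^{-2a_0}\ee^{T_\omega(0)/b}$.

Let $\tilde E$ be the regular solution with $\tilde E(0)=1$. It is positive and increasing on $\{z\le\sqrt\omega\}$. The function $v=\tilde E'/\tilde E$ solves $v'=\omega-z^2-v^2-\frac{d-1}rv$, so $v\ge\sqrt{\omega-z^2}-c$ for $r\ge C_c$. Hence $\tilde E\approx\ee^{S_\omega/b}$ on this set. At $z=\sqrt\omega+c$, the reduced Cauchy data of $E_\omega$ are of order one, by the Wronskian identity. Therefore $E_\omega/\tilde E\approx\ee^{-S_\omega(\infty)/b}$, after changing the sign of $O_\omega$ if necessary. The remaining bounds follow.
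\end{proof}

\section{The ground state and the ring}\label{S:bumps}

\subsection{Preliminaries on linearized operators}
Let $V=Q^{4/d}$ on $\R^d$, or $V=W^{4/d}$ on $\R$. Set
\[
L_+=-\Delta+1-p_*V,\quad L_-=-\Delta+1-V,\quad V_1=\Big(1+\frac2d\Big)V,\quad V_2=\frac2dV .
\]
We use the following classical facts (see \cite[Section 2]{CGNT}). The operator $L_-$ is non negative, with kernel spanned by the ground state. The operator $L_+$ is invertible on radial (or even) functions. On odd functions on the line, it is non negative with kernel $\R W'$. The other harmonics lead to the system
\begin{equation}\label{sys}
(-\Delta+1-V_1)a-V_2c=\Omega a,\qquad(-\Delta+1-V_1)c-V_2a=-\Omega c .
\end{equation}
Equivalently, $L_-(a-c)=\Omega(a+c)$ and $L_+(a+c)=\Omega(a-c)$.

\begin{lemma}\label{le:core}
On $\R^d$ with $\Omega>1$, the system \eqref{sys} has no non zero radial solution in $L^2\times L^2$.
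\end{lemma}

\begin{proof}
Kim \cite{Kim} proves, in every dimension and for every energy subcritical power, that the linearized operator at the ground state has no non-threshold embedded eigenvalue. The lemma is a special case.

Here is an independent proof for $d=2,3$. We may take $a,c$ real. Then
\[
\Omega\big(\|a\|_{L^2}^2-\|c\|_{L^2}^2\big)=\ip{L_-(a-c)}{a-c}\ge0 .
\]
In reduced form, $a''+Ka=-V_2c$, where $K=\Omega-1+V_1+\frac{(d-1)(3-d)}{4r^2}$ is positive and decreasing. Integrating the derivative of $(a'^2/K+a^2)^{1/2}$ from infinity, we obtain
\[
|a(r)|\le\int_r^\infty\sqrt w\,|c|,\qquad w=\frac{V_2^2}{V_1}=\frac4{d(d+2)}Q^{\frac4d}.
\]
By duality, $\|a\|_{L^2}^2\le C_w\|c\|_{L^2}^2$, where $C_w$ is the best constant in $\int_0^\infty w\phi^2\le C_w\int_0^\infty\phi'^2$ for $\phi(0)=0$. Testing the sharp Gagliardo--Nirenberg inequality \cite{We} on a Gaussian gives $\|Q\|_{L^2(\R^d)}^{4/d}<\pi(1+\frac d2)(1+\frac2d)^{d/2}$. For $d=2$, we get
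\[
C_w\le\int_0^\infty rw\,dr=\frac1{4\pi}\|Q\|_{L^2(\R^2)}^2<1 .
\]
For $d=3$, the sharp Sobolev inequality gives
\[
C_w\le\frac{\|w\|_{L^{3/2}(\R^3)}}{3(\pi/2)^{4/3}}<\frac4{15}\cdot\frac{17}{5.4}<1 .
\]
Hence $a=c=0$.
\end{proof}

On the line we need more: the ring must not reflect any wave totally.

\begin{lemma}\label{le:ring}
Let $(a,c)$ solve \eqref{sys} on $\R$, with $c\in L^2$. Then $a=c=0$ in each of the following cases:
\begin{enumerate}
\item $\Omega>1$, and $a(x)\to0$ as $x\to+\infty$;
\item $d=2$, $0<\Omega<1$, and either $a\in L^2$ or $a=o(\ee^{-\sqrt{1-\Omega}\,x})$ as $x\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa=2/d\in(0,1]$, $\Sigma=\sech^2\kappa x$ and $D=\partial_x+\tanh\kappa x$. Then $V=(1+\kappa)\Sigma$ and $L_-=D^*D$. Set
\[
M=-\partial_x^2+1-(1-\kappa)^2\Sigma,\qquad\tilde V=\kappa(1-\kappa)\Sigma .
\]
One has $DD^*=M-\tilde V$ and $DL_+D^*=D^*(M+\tilde V)D$. The second formula is the conjugation identity of \cite[Section 3]{CGNT}, and it follows by expansion from $\Sigma'=-2\kappa\Sigma\tanh\kappa x$. Hence $h=D^2(a-c)$ satisfies
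\[
(M-\tilde V)(M+\tilde V)h=\Omega^2h .
\]
It is enough to prove $h=0$. Indeed, $a-c$ then belongs to the span of $W$ and $xW$, which is annihilated by $L_+L_-$, so that $a-c=a+c=0$.

In case (ii), $(1-\partial_x^2)^2h=\Omega^2h$. Thus $h$ is a combination of $\ee^{\pm\sqrt{1-\Omega}x}$ and $\ee^{\pm\sqrt{1+\Omega}x}$. If $a\in L^2$, then $h\in L^2$ and $h=0$. Otherwise, since $V=O(\ee^{-2|x|})$, the equations give $a=O(\ee^{\sqrt{1-\Omega}|x|})$ and then $c=O(\ee^{-|x|})$. The derivatives satisfy the same bounds as the functions. So $h=o(\ee^{-\sqrt{1-\Omega}x})$ at $+\infty$ and $h=O(\ee^{\sqrt{1-\Omega}|x|})$ at $-\infty$, which forces $h=0$.

In case (i), $a$, $c$ and their derivatives are bounded on $\R$ and tend to $0$ at $+\infty$. The same holds for $\tilde a=\Omega^{-1}(M+\tilde V)h+h$ and $\tilde c=\tilde a-2h$. These functions solve
\[
\tilde a''+K\tilde a=-\tilde V\tilde c,\qquad(M+\Omega)\tilde c=\tilde V\tilde a,\qquad K=\Omega-1+(1-\kappa)^2\Sigma .
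\]
In particular $\tilde c\in H^2$. The function $K$ increases on $\R_-$ and decreases on $\R_+$. Gronwall's lemma for $(|\tilde a'|^2/K+|\tilde a|^2)^{1/2}$, starting from $+\infty$, gives
\[
|\tilde a(x)|\le\sqrt{K(0)/K(x)}\int_\R\tilde VK^{-\frac12}|\tilde c| .
\]
Since $\int\tilde V^2/K\le\kappa^2\int\Sigma=2\kappa$, the second equation yields
\begin{align*}
\big(\Omega+1-(1-\kappa)^2\big)\|\tilde c\|_{L^2}^2&\le\int\tilde V|\tilde a||\tilde c|\le2\kappa\sqrt{K(0)}\,\|\tilde c\|_{L^2}^2\\
&\le\big(\kappa^2+\Omega-1+(1-\kappa)^2\big)\|\tilde c\|_{L^2}^2 .
\end{align*}
As $\kappa^2+2(1-\kappa)^2<2$, we get $\tilde c=0$, then $\tilde a=0$ and $h=0$.
\end{proof}

\subsection{Construction of the two bumps}
The tails of the bumps are measured by
\[
A=\ee^{-S_q(z)/b},\qquad B=\ee^{-|S_1(z)-S_1(z_R)|/b}.
\]
The ball $Z_0=\{A\ge\eps\}$ and the shell $Z_1=\{B\ge\eps\}$ have width $O(\eta)$ in the variable $z$. Let $Z=Z_0\cup Z_1$. Fix an even, smooth, non zero function $\zeta\ge0$ supported in $[-1,1]$, and set
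\[
\zeta_0=\zeta(r),\qquad\zeta_1=r^{-\frac{d-1}2}\zeta(r-R),\qquad\zeta_2=(r-R)\zeta_1 .
\]
The radius of the ring is determined as for solutions concentrating on spheres \cite{AMN}.

\begin{lemma}\label{le:bumps}
There exist $\mu\in\R$ and non negative $Q_0,Q_1\in H^2$, supported in $Z_0,Z_1$ and depending continuously on the parameters, such that
\begin{gather*}
(H+q)Q_0=Q_0^p+g_0,\qquad(H+1)Q_1=Q_1^p-\mu\zeta_2+g_1,\\
Q_0\le CA^{1-\vartheta},\qquad Q_1\le CB^{1-\vartheta},\qquad|g_j|\le C\eps^{1-\vartheta}\mathbf 1_{Z_j},\qquad|\mu|\preceq1 .
\end{gather*}
The differences $Q_0-q^{\frac d4}Q(\sqrt q\,r)$ and $Q_1-k^{\frac d2}W(k(r-R))$ tend to $0$ uniformly. Moreover, $\pm\mu\ge c_\delta b$ when $z_R=z_*\pm\delta$.
\end{lemma}

\begin{proof}
Let $x=r-R$ and $W_k=k^{d/2}W(kx)$. Consider on the line the equation
\begin{equation}\label{ringeq}
-v''+\Big(1-z^2+\frac{(d-1)(d-3)}{4r^2}\Big)v-\Big(\frac Rr\Big)^{\frac{(d-1)(p-1)}2}v_+^p=-\tilde\mu\,x\zeta,
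\end{equation}
where $\tilde\mu=\int vx\zeta\,dx$ and the coefficients are extended outside $Z_1$ by their boundary values. They differ from $k^2$ and $1$ by $O(\min(\eta,b|x|)+b^2)$. The linearization of the limit equation at $W_k$ is a rescaled $L_++(\cdot,x\zeta)x\zeta$, which is invertible. Also $p-p_*=O(s)$. The contraction principle in $H^1(\R)$ thus gives a solution $v=W_k+O(b)$, continuous in the parameters.

This solution is positive on $[-1,1]$, hence everywhere by the maximum principle. For small $\eta$, comparison with exponentials gives $|v|+|v'|\le C\ee^{-(1-\vartheta/2)k|x|}$. We define $Q_1$ by cutting off $(R/r)^{(d-1)/2}v$ in layers of width one at the ends of $Z_1$, and we set $\mu=R^{(d-1)/2}\tilde\mu$.

Multiply \eqref{ringeq} by $W_k'$ and expand the coefficients to first order in $b$. Using $\int W_k^{p_*+1}=\frac{2(p_*+1)}{p_*+3}k^2\int W_k^2$, we find
\[
-\tilde\mu\int x\zeta W_k'=\frac b{2z_R}\Big(z_R^2-\frac{d-1}{d+1}(1-z_R^2)\Big)\int W_k^2+o(b).
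\]
The bracket has the sign of $z_R-z_*$, and $\int x\zeta W_k'<0$. This gives the sign of $\mu$.

The construction of $Q_0$ is the same, in $H^1_{\rm rad}(\R^d)$. No multiplier is needed, since $L_+$ is invertible there. Uniform convergence follows from elliptic regularity.
\end{proof}

\section{Solutions of the modified nonlinear equation}\label{S:mod}

We look for $\Phi=\Phi^0+\phi$, where $\Phi^0=Q_0+\ee^{\ii\theta}Q_1$. Define
\[
\mu_0=\Im\ip{\phi_0}{\zeta_0},\qquad\mu_1=\Im\ip{\phi_1}{\zeta_1},\qquad\mu_2=\mu+\Re\ip{\phi_1}{\zeta_2}.
\]
In this section we solve
\begin{equation}\label{mod}
\Phi=\cG_sN,\qquad N=f(\Phi)-\ii\mu_0\zeta_0-\ee^{\ii\theta}(\ii\mu_1\zeta_1+\mu_2\zeta_2).
\end{equation}
Let $f'$ be the real differential of $f$, and set
\begin{align*}
\cV\phi&=f'(\Phi^0)\phi-\ii\mu_0\zeta_0-\ee^{\ii\theta}\big(\ii\mu_1\zeta_1+(\mu_2-\mu)\zeta_2\big),\\
\cN(\phi)&=f(\Phi^0+\phi)-f(\Phi^0)-f'(\Phi^0)\phi .
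\end{align*}
By \eqref{left}, equation \eqref{mod} is equivalent to
\begin{equation}\label{fix}
(I-\cG_0\cV)\phi=\cG_0\big(\cN(\phi)-g_0-\ee^{\ii\theta}g_1\big)+(\cG_s-\cG_0)N .
\end{equation}
On $Z_j$, the real linear operator $\cV$ couples the harmonic $n$ only to the harmonic $2j-n$, since
\begin{equation}\label{pair}
(f'(\Phi^0)\phi)_n=Q_j^{p-1}\Big(\frac{p+1}2\phi_n+\frac{p-1}2\overline{\phi_{2j-n}}\Big).
\end{equation}

\subsection{The weights}
Set
\begin{gather*}
w_\infty=\eps\sqrt s,\qquad w_0=\min(A,\eps),\qquad w_1=\max(\min(B,\eps),w_\infty),\\
w_-=\min(w_0,w_1),\quad w_+=\max(w_0,w_1),\quad w_2=\max\big(w_-(w_+/\eps)^\varsigma,w_\infty\big).
\end{gather*}
We take $\delta$ so small that $\eps^\vartheta\le\beta_j/\sqrt s\le\eps^{-\vartheta}$. Part (iii) of the next lemma is the reason why the two bumps can be superposed.

\begin{lemma}\label{le:w}
\begin{enumerate}
\item One has $w_\infty\le w_2\le w_-\le w_+\le\eps$. On $Z_0$, $w_0=\eps$ and $w_1=w_2=w_\infty$. On $Z_1$, $w_1=\eps$ and $w_0=w_2=A<\eps$. For $z\ge1$, $(w_0,w_1,w_2)=(\beta_0,\beta_1,w_\infty)$.
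\item For $n=0,1,2$, $w_n(z')\le w_n(z)\,\ee^{|S_{\omega_n}(z)-S_{\omega_n}(z')|/b}$.
\item One has $w_-w_0^\sigma\le\eps^\varsigma w_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{gap}
\inf_{z\ge0}\Big(\sigma S_{q_*}(z)+\max\big(S_{q_*}(z),|S_1(z)-S_1(z_*)|\big)\Big)>T_* .
\end{equation}
The function $S_{q_*}$ is non decreasing, $\sigma S_{q_*}-S_1$ is non increasing, and $S_1'\ge2k_*$ on $[0,z_*]$. So it suffices to find $z_1\le z_*$ such that
\[
(1+\sigma)S_{q_*}(z_1)>T_*,\qquad\sigma S_{q_*}(z_1)+2k_*(z_*-z_1)>T_* .
\]
For $d=2$, take $z_1=\frac12\sqrt{q_*}$. Then $S_{q_*}(z_1)=(\frac\pi6+\frac{\sqrt3}4)q_*>0.37$ and $2k_*(z_*-z_1)>0.32$, while $T_*<0.62$.

For $d\ge3$, take $z_1=\sqrt{q_*}$, so that $S_{q_*}(z_1)=T_*$. We need
\[
\sqrt{1-d^{-2}}-2k_*\sqrt{q_*}>(1-\sigma)T_* .
\]
The left side increases with $d$. It is positive for $d=3$, larger than $0.2$ for $d=5$, and larger than $0.29$ for $d=9$. The right side vanishes for $d\le4$. For $5\le d\le8$, it is at most $\frac12T_*<0.2$. For $d\ge9$, it is less than $0.286$, because $T_*\le(\frac\pi4-\frac12)(1+\frac4d)$. This proves \eqref{gap}.

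By \eqref{gap}, $\min(A,B)A^\sigma\le\ee^{-c/b}\sqrt s$, with $c>0$ independent of small $\eta$ and $\delta$. Since $w_-\le\max(\min(A,B),w_\infty)$, this gives (iii). The value $z=0$ in \eqref{gap} shows that $B\le w_\infty$ on $Z_0$, and (i) follows. Part (ii) is clear for $n=0,1$. For $n=2$, we use
\[
b|\partial_z\log w_2|\le(1+\varsigma)S_1'\le S_{\omega_2}',
\]
which holds because $(1+\varsigma)^2\le\frac{25}{16}<2-q=\omega_2$.
\end{proof}

Let $\phi_\infty$ be the sum of the harmonics $n\notin\{0,1,2\}$ of $\phi$, and let
\[
\rho_\phi=\sum_{n=0}^2\frac{|\phi_n|}{w_n}+\frac{\|\phi_\infty\|_{H^1(\T)}}{w_\infty},\qquad
\|\phi\|_w=\|\rho_\phi\|_{L^{p+1}},\qquad\|F\|_w'=\|\rho_F\|_{L^{\frac{p+1}p}} .
\]
From \eqref{G}, \eqref{agmon}, \eqref{pair} and Lemma~\ref{le:w}, we obtain
\begin{equation}\label{wG}
\|\cG_0F\|_w\preceq\|F\|_w',\qquad\|\cV\phi\|_w'\preceq\|\phi\|_w .
\end{equation}

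\subsection{The linear problem}
Let $\chi=\ee^{-\gamma r}\mathbf 1_{Z_0}+\ee^{-\gamma|r-R|}\mathbf 1_{Z_1}$ and $A_R=A(z_R)$. By \eqref{num} and Lemma~\ref{le:bumps},
\begin{equation}\label{chi}
Q_j^{p-1}\le C\chi^2,\qquad\chi\max(A/A_R,A_R/A)\le C\ \text{ on }Z_1 .
\end{equation}
Thus $\cV=\chi\cW\chi$, where $\cW$ is uniformly bounded on $\cH=L^2(Z;L^2(\T))$. We split $\cH$ into four subspaces:
\begin{itemize}
\item $\cH_0$ is the harmonic $0$ on $Z_0$;
\item $\cH_1$ is the harmonic $1$ on $Z_1$;
\item $\cH_2$ consists of the harmonics $0$ and $2$ on $Z_1$;
\item $\cH_\infty$ consists of all the other components.
\end{itemize}
Let $\cK=\chi\cG_0\chi$. Let $\cK^\flat$ be obtained from $\cK$ by deleting, for $n=0,1,2$, the part of the kernel which connects $Z_0$ and $Z_1$. Both $\cK^\flat$ and $\cW$ preserve the splitting, and $\|\cK-\cK^\flat\|\to0$ by \eqref{agmon}. Last, let $\cK^\sharp$ be the operator on $\cH_2$ obtained from $\cK^\flat$ by replacing $\mathcal R(q)$ with $\Gamma_q$.

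\begin{lemma}\label{le:inv}
For small $s$, the operators $I-\cK^\flat\cW$ and $I-\cK\cW$ have uniformly bounded inverses on $L^2(Z;H^j(\T))$, $j=0,1$. Moreover, $\|\xi\|\le C\|(I-\cK^\sharp\cW)\xi\|$ on $\cH_2$.
\end{lemma}

\begin{proof}
We call the harmonic $n$ \emph{closed} on $Z_j$ if $\omega_n>z^2$ there, and \emph{open} otherwise. By \eqref{num}, the open harmonics are $n\le-1$ on both zones, and $n=0$ on $Z_1$ if $d\ge3$. In all cases, $|\omega_n-z^2|\ge c$ on $Z$.

\textbf{Step 1.} Compactness. Suppose that along a sequence $s\to0$, with convergent parameters, $\|\xi\|=1$ and $\xi-\cK^\flat\cW\xi\to0$ in $\cH$. Let $F=\chi\cW\xi$, and define $\phi$ on $Z$ by $\chi\phi=\cK^\flat\cW\xi$. On $Z$,
\[
(H+\omega_n)\phi_n=F_n,\qquad F=\cV\phi+\chi\,o_{\cH}(1).
\]
By Lemma~\ref{le:green}~(ii) and (iii), the closed harmonics of $\phi$ are bounded in $L^2$, and the open ones are bounded in $L^\infty$ in reduced form. Furthermore, the $n$th component of $\cK^\flat$ satisfies
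\begin{equation}\label{high}
\|\cK_n^\flat\|\le C(1+|n|)^{-\frac12}+\ee^{-c/b}.
\end{equation}
By elliptic regularity, along a subsequence, each $\phi_n$ converges locally near $r=0$, and its reduced form converges locally in the variable $x=r-R$. Since $\chi$ decays, $\chi\phi_n$ converges strongly. By \eqref{high}, the limits are not all zero. The limits of the closed harmonics belong to $L^2$.

\textbf{Step 2.} The limits vanish. The limits in $\cH_0$ and $\cH_1$ solve equations for $L_\pm$ in which the kernels have been removed by the positive rank one terms. So they are zero. The other limits form pairs $(a,c)$, arising from $(\phi_{j-n},\overline{\phi_{j+n}})$ on $Z_j$ with $n\ge1$. After scaling, they solve \eqref{sys}, with $\Omega=n\nu/q>1$ on $Z_0$ and $\Omega=n\nu/k^2$ on $Z_1$. The component $c$ is always closed. The component $a$ is closed only if $d=2$ and $j=n=1$, and then Lemma~\ref{le:ring}~(ii) applies.

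Consider an open harmonic $m$. If $m=0$, we restrict $F_m$ to $Z_1$. The contribution of each zone to $\Im\ip{\phi_m}{F_m}$ converges to a multiple of $\Im\int V_2a\bar c$. This quantity is zero, by the second equation of \eqref{sys} multiplied by $\bar c$. So \eqref{flux} gives $\ip{F_m}{E_{\omega_m}}\to0$. Using \eqref{flux} again, with Lemma~\ref{le:green}~(ii), we obtain in reduced form
\begin{equation}\label{volt}
|\phi_m(r)|\le o(1)+C\int_r^\infty|F_m|\,dr',\qquad r\ge C .
\end{equation}
On $Z_1$, this shows that $a\to0$ at $+\infty$. The pair vanishes by Lemma~\ref{le:ring}~(i), and so $F_m\to0$ in $L^1(Z_1,dr)$. If $m\le-1$, \eqref{volt} now shows that the limit on $Z_0$ decays exponentially. That pair vanishes by Lemma~\ref{le:core}. All limits are zero, which is a contradiction.

\textbf{Step 3.} Conclusion. We have a uniform lower bound for $I-\cK^\flat\cW$ on $\cH$. By \eqref{high}, $\cK^\flat$ is the sum of a compact operator and a small one. Thus $I-\cK^\flat\cW$ has index zero and is invertible. The translation by $h$ in $\theta$ commutes with $\cK^\flat$, and its commutator with $\cW$ is $O(|h|)$. This gives the case $j=1$. The result for $\cK$ follows from a Neumann series.

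For $\cK^\sharp$, we repeat Step~1 on $\cH_2$. For $r<r'$, the reduced kernel of $\Gamma_q$ solves the homogeneous equation in $r$, with Cauchy data $(0,1)$ at $r'$. By \eqref{num}, on $Z_1$ it is $O(\ee^{\gamma'|r-r'|})$ for some $\gamma'$ with $(q-z_R^2)_+^{1/2}\le\gamma'<\gamma$. So the harmonic $0$ is $O(\ee^{-\gamma x})$ for $x\ge0$ and $O(\ee^{\gamma'|x|})$ for $x\le0$. We obtain again a non zero limit, and it contradicts Lemma~\ref{le:ring}.
\end{proof}

\begin{lemma}\label{le:winv}
The operator $I-\cG_0\cV$ is invertible on $\cX^0$. Its inverse has norm $\preceq1$, both on $\cX^0$ and for $\|\cdot\|_w$.
\end{lemma}

\begin{proof}
The solution of $\phi-\cG_0\cV\phi=g$ is
\[
\phi=g+\cG_0\chi\cW\xi,\qquad\xi=(I-\cK\cW)^{-1}\chi g .
\]
Since $|Z|\preceq1$, this proves the bound on $\cX^0$.

Let $\|g\|_w\le1$, and use the norm of $L^2(Z;H^1(\T))$. By Lemma~\ref{le:w}~(i) and \eqref{chi}, the components of $\chi g$ in $\cH_0,\cH_1,\cH_2,\cH_\infty$ are respectively
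\begin{equation}\label{sizes}
\preceq\eps,\qquad\preceq\eps,\qquad\preceq A_R,\qquad\preceq w_\infty .
\end{equation}
Hence $\|\xi\|\preceq\eps$. The term $(\cK-\cK^\flat)\cW\xi$ also satisfies \eqref{sizes}. Indeed, by \eqref{agmon}, its $\cH_2$ component involves kernels which are $\preceq\varpi\varpi A/\eps$, with $A$ evaluated on $Z_1$. Its $\cH_\infty$ component involves only $n=1,2$, whose kernels are $\preceq\varpi\varpi\,\eps^{-1}\sup_{Z_0}B$, and $\sup_{Z_0}B\le w_\infty$.

Since $(I-\cK^\flat\cW)^{-1}$ preserves the splitting, $\xi$ satisfies \eqref{sizes}. Then $\|\chi\cW\xi\|_w'\preceq1$ by \eqref{chi}, and we conclude by \eqref{wG}.
\end{proof}

\subsection{Construction of a family of solutions}

\begin{proposition}\label{pr:fix}
For small $s$, equation \eqref{mod} has a solution with
\[
\|\phi\|_w\le\eps^{-2\vartheta},\qquad\|\cN(\phi)\|_w'\le\eps^{\varsigma/2}.
\]
The map $(t_0,t_1,z_R)\mapsto(\mu_0,\mu_1,\mu_2)$ is continuous.
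\end{proposition}

\begin{proof}
Write $|\cdot|$ for the norm of $H^1(\T)$. Let $v,\tilde v$ be multiples of the same $\ee^{\ii j\theta}$, $j\in\{0,1\}$, and let $h\in H^1(\T)$. Then
\begin{align*}
|f(v+h)-f(v)-f'(v)h|&\le C(|v|+|h|)^{p-1-\sigma}|h|^{1+\sigma},\\
|(f'(v)-f'(\tilde v))h|&\le C(|v|+|\tilde v|)^{p-1-\sigma}|v-\tilde v|^\sigma|h| .
\end{align*}
Indeed, by phase invariance we may take $j=0$. The $\theta$-derivative of the first expression is then $(f'(v+h)-f'(v))\partial_\theta h$, so only the H\"older continuity of $f'$ is used.

Let $\|\phi\|_w\le\eps^{-2\vartheta}$ and $\rho=\rho_\phi+\mathbf 1_Z$. At a given point $y$, choose $j\in\{0,1\}$ with $w_j=w_+$. By Lemma~\ref{le:w}~(i), $\Phi^0=Q_j\ee^{\ii j\theta}$ at this point. Write $\Phi=v+h$ with $v=(Q_j+\phi_j)\ee^{\ii j\theta}$, so that $|h|\le Cw_-\rho$. Then
\begin{align*}
\cN(\phi)={}&\big[f(v)-f(\Phi^0)-f'(\Phi^0)(v-\Phi^0)\big]+\big[f'(v)-f'(\Phi^0)\big]h\\
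&+\big[f(v+h)-f(v)-f'(v)h\big].
\end{align*}
We estimate the three terms, omitting a factor $C\rho^p$.
\begin{itemize}
\item The first contains only the harmonic $j$, and is bounded by $w_j^{1+\sigma}\le\eps^\varsigma w_j$.
\item The third, and the second if $j=0$, are bounded by $w_-w_0^\sigma\le\eps^\varsigma w_\infty$.
\item If $j=1$, the second couples $n$ to $2-n$. Its harmonics $0$ and $2$ are bounded by $w_+^\sigma w_-\le\eps^\varsigma w_2$, and the rest by $w_+^\sigma w_\infty\le\eps^\varsigma w_\infty$.
\end{itemize}
Hence $\|\cN(\phi)\|_w'\preceq\eps^{\varsigma-2p\vartheta}$, which implies the stated bound.

Next, $\|g_0+\ee^{\ii\theta}g_1\|_w'\preceq\eps^{-\vartheta}$. Also $\|N\|_{\cY^1}\preceq1$, so $\|(\cG_s-\cG_0)N\|_w\preceq s/w_\infty\ll1$. By \eqref{wG} and Lemma~\ref{le:winv}, the map defined by \eqref{fix} preserves the ball $\|\phi\|_w\le\eps^{-2\vartheta}$.

This ball is closed in $\cX^0$. It is contained in a ball of $\cX^1$ of radius $s^c$, for some $c>0$ independent of the parameters. On the latter ball, since $H^1(\T)\subset L^\infty(\T)$,
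\[
\|\cN(\phi)-\cN(\tilde\phi)\|_{\cY^0}\preceq s^{c\sigma}\|\phi-\tilde\phi\|_{\cX^0}.
\]
With \eqref{G}, the map is therefore a uniform contraction for the $\cX^0$ norm, and it has a fixed point in the weighted ball. Finally, $\cG_{s'}$ and $\cV$ are strongly continuous in the parameters, and so is the uniformly bounded operator $(I-\cG_0\cV)^{-1}$. Thus the fixed point is continuous in $\cX^0$.
\end{proof}

\section{Matching}\label{S:match}

We now choose the parameters so that the three multipliers vanish. Let $\phi$ be given by Proposition~\ref{pr:fix}. The amplitude radiated by the harmonic $n$ is $\ell_n=\ip{N_n}{E_{\omega_n}}$.

\begin{lemma}\label{le:amp}
If $\mu_2=0$, then $|\ell_0|\approx\beta_0$, $|\ell_1|\approx\beta_1$ and $|\ell_2|\preceq\eps^{1-2\vartheta}\sqrt s$.
\end{lemma}

\begin{proof}
Recall that $N=f(\Phi^0)+\cV\phi-\mu\ee^{\ii\theta}\zeta_2+\cN(\phi)$. Here $|\mu|=|\Re\ip{\phi_1}{\zeta_2}|\preceq\eps^{1-2\vartheta}$. By Lemmas \ref{le:green}~(iv) and \ref{le:w}~(ii),
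\[
|\ip{F_n}{E_{\omega_n}}|\preceq w_n(\infty)\|F\|_w',\qquad n=0,1,2 .
\]
This gives the bound on $\ell_2$. It also shows that $\cN(\phi)$ contributes $\preceq\eps^{\varsigma/2}\beta_j$ to $\ell_j$, for $j=0,1$.

On $Z_0$, we have $0<E_q\approx\beta_0/A$. Since $Q_0\ge0$ and $p(1-\vartheta)>1$, it follows that $\ip{Q_0^p}{E_q}\approx\beta_0$. Moreover,
\[
|\ip{\mathbf 1_{Z_0}(\cV\phi)_0}{E_q}|\preceq\eps^{1-2\vartheta}\beta_0\sup_{Z_0}A^{\varsigma-1}\le\eps^{\varsigma/2}\beta_0 .
\]
Thus $\ell'=\ip{\mathbf 1_{Z_0}N_0}{E_q}$ satisfies $|\ell'|\approx\beta_0$. On $Z_1$, we have $0<E_1\preceq\beta_1/B$, and $E_1\approx\beta_1$ for $|r-R|\le1$. The same argument gives $|\ip{\mathbf 1_{Z_1}N_1}{E_1}|\approx\beta_1$. The term $\mathbf 1_{Z_0}(\cV\phi)_1$ contributes $\preceq\eps^{-2\vartheta}w_\infty\le\eps^{1/2}\beta_1$ to $\ell_1$. Hence $|\ell_1|\approx\beta_1$.

It remains to show that the ring does not cancel the wave emitted by the ground state. We have
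\[
|\ell_0-\ell'-\ell''|\preceq\eps^{\varsigma/2}\beta_0,\qquad\ell''=\ip{\mathbf 1_{Z_1}(\cV\phi)_0}{E_q}.
\]
Let $\xi$ be the $\cH_2$ component of $\chi\phi$. By \eqref{chi} and Lemma~\ref{le:green}~(iv),
\[
|\ell''|\preceq\frac{\beta_0}{A_R}\|\xi\|,\qquad\|\chi O_q\|_{L^2(Z_1)}\preceq\frac{A_R}{\beta_0}.
\]
On $Z_1$, we have $\mathcal R(q)\mathbf 1_{Z_0}N_0=\ell'O_q$. So the harmonics $0$ and $2$ of \eqref{mod}, restricted to $Z_1$, read
\[
(I-\cK^\flat\cW)\xi=(\ell'\chi O_q,0)+\mathcal E,\qquad\|\mathcal E\|\preceq\eps^{\varsigma/2}A_R .
\]
The error $\mathcal E$ collects the contributions of $\cN(\phi)$, of $\mathbf 1_{Z_0}(\cV\phi)_2$ and of $\cG_s-\cG_0$. Their sizes are $\eps^{\varsigma/2}A_R$, $\eps^{-2\vartheta}w_\infty$ and $s$, and $A_R\ge\beta_0$. Lemma~\ref{le:inv} gives $\|\xi\|\preceq A_R$, and hence $|\ell_0|\preceq\beta_0$.

By \eqref{flux}, the same equation can be written
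\[
(I-\cK^\sharp\cW)\xi=\big((\ell'+\ell'')\chi O_q,0\big)+\mathcal E .
\]
The last part of Lemma~\ref{le:inv} now gives $|\ell''|\preceq|\ell'+\ell''|+\eps^{\varsigma/2}\beta_0$. Therefore
\[
\beta_0\preceq|\ell'|\preceq|\ell_0|+\eps^{\varsigma/2}\beta_0,
\]
which is the lower bound.
\end{proof}

\begin{proposition}\label{pr:match}
For small $s$, there is a point of the cube at which $\mu_0=\mu_1=\mu_2=0$. At this point, $\Phi=\cG_sf(\Phi)$.
\end{proposition}

\begin{proof}
Assume first that $\mu_2=0$. Since $\Phi\in\cX^1$, for almost every $y$,
\[
\Im\int_\T\Phi\overline{f(\Phi)}\,d\theta=0,\qquad\Re\int_\T\partial_\theta\Phi\,\overline{f(\Phi)}\,d\theta=0 .
\]
Let $I_n=\Im\ip{\Phi_n}{N_n}=\Im\ip{\mathcal R_s(\omega_n)N_n}{N_n}$. The two identities give
\begin{equation}\label{noether}
\mu_0\,\Re\ip{\Phi_0}{\zeta_0}=\sum_n(1-n)I_n,\qquad\mu_1\,\Re\ip{\Phi_1}{\zeta_1}=\sum_nnI_n .
\end{equation}
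The coefficients of $\mu_0$ and $\mu_1$ are positive. By \eqref{res} and Minkowski's inequality,
\[
\sum_{n\ne0,1,2}(1+|n|)|I_n|\preceq\|N_\infty\|_{\cY^1}^2\preceq\eps^{2-4\vartheta}s .
\]
By \eqref{res}, \eqref{flux} and Lemma~\ref{le:amp}, we also have
\[
|I_2|\preceq|\ell_2|^2+s\|N_2\|_{L^{(p+1)/p}}^2\preceq\eps^{2-4\vartheta}s .
\]

For $j=0,1$, let $F_j=(H+\omega_j)Q_j$. Then $\|N_j-F_j\|_{L^{(p+1)/p}}\preceq\eps^{1-2\vartheta}$. Differentiating \eqref{left} at $s'=0$ gives
\[
\ip{\partial_{s'}\mathcal R_{s'}(\omega_j)|_{s'=0}F_j}{F_j}=-\ii b\|Q_j\|_{L^2}^2 .
\]
By Taylor's formula in $s'$, \eqref{res} and \eqref{flux},
\[
I_j=|\ell_j|^2-bs\big(\|Q_j\|_{L^2}^2+o(1)\big).
\]
Thus, by \eqref{noether} and Lemma~\ref{le:amp}, $\mu_j$ has the sign of a difference of the form $s^{t_j+o(1)}-s^{1+o(1)}$. So, when $\mu_2=0$,
\begin{equation}\label{signs}
\mu_j>0\ \text{ if }t_j=1-\delta,\qquad\mu_j<0\ \text{ if }t_j=1+\delta .
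\end{equation}
Without any assumption, Lemma~\ref{le:bumps} gives $\pm\mu_2>0$ if $z_R=z_*\pm\delta$, because $\mu_2-\mu$ is exponentially small.

Compose the map $(t_0,t_1,z_R)\mapsto(t_0+\mu_0,t_1+\mu_1,z_R-\mu_2)$ with the nearest point projection on the cube. By Brouwer's theorem, the composition has a fixed point. If $\mu_2>0$ there, then $z_R=z_*-\delta$, where $\mu_2<0$. The case $\mu_2<0$ is excluded in the same way, so $\mu_2=0$. Now \eqref{signs} applies, and it gives $\mu_0=\mu_1=0$.
\end{proof}

\section{Solutions in the energy space}\label{S:H1}

Fix $s$, let $\Phi$ be given by Proposition~\ref{pr:match}, and define $u_*$ as in Theorem~\ref{th1}. Since $\cX^1\subset\mathcal C(\T;L^{p+1})$, we have $u_*\in\mathcal C((-\infty,0);L^{p+1})$. Moreover $u_*(t)\ne0$ for all $t$, and $\mathcal Su_*=u_*$. The change of variables \eqref{var} transforms the free Schr\"odinger flow into $\ee^{-\ii\tau(H+\ii bs)}$. Hence the equation $\Phi=\cG_sf(\Phi)$ means
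\[
u_*(t)=\ii\int_{-\infty}^t\ee^{\ii(t-t')\Delta}f(u_*(t'))\,dt',
\]
with absolute convergence in $L^{p+1}$.

The norm of $\ee^{\ii t\Delta}$ from $L^{(p+1)/p}$ to $L^{p+1}$ is locally integrable in $t$, and $f$ is $\mathcal C^1$ from $L^{p+1}$ to $L^{(p+1)/p}$. So on a compact interval, an equation
\begin{equation}\label{duh}
v(t)=h(t)+\ii\int_{\bar t}^t\ee^{\ii(t-t')\Delta}f(v(t'))\,dt'
\end{equation}
has at most one solution in $\mathcal C_tL^{p+1}$. Its linearization is of Volterra type, hence invertible. Thus the set of $h$ for which \eqref{duh} is solvable is open, and $h\mapsto v$ is $\mathcal C^1$.

The next step follows the strategy used in \cite{Li1} for self-similar profiles: a stable manifold of finite codimension contains localized data.

\begin{proposition}\label{pr:H1}
There is a radial solution $u\in\mathcal C([-1,0);H^1)$ of \eqref{NLS} such that $u(-1)\in\mathcal C_c^\infty$ and $\mathcal S^ju\to u_*$ in $\mathcal C([-1,-\Lambda^2];L^{p+1})$ as $j\to\infty$.
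\end{proposition}

\begin{proof}
Let $\mathcal D$ be the space of free waves $\ee^{\ii(t+1)\Delta}g$ with radial $g\in\mathcal C_c^\infty$. Let $\mathcal F$ be its closure in $\mathcal C([-1,0];L^{p+1})$, viewed as a real Banach space. It contains the radial $H^1$ free waves. By approximation of the source term, it also contains
\[
h_*(t)=\ii\int_{-\infty}^{-1}\ee^{\ii(t-t')\Delta}f(u_*)\,dt' .
\]
For $h\in\mathcal F$ close to $h_*$, solve \eqref{duh} on $[-1,-\Lambda^2]$ with $\bar t=-1$, and set
\[
\mathcal P(h)=\mathcal S\Big(h+\ii\int_{-1}^{-\Lambda^2}\ee^{\ii(t-t')\Delta}f(v)\,dt'\Big)\in\mathcal F .
\]
The map $\mathcal P$ is $\mathcal C^1$, and $\mathcal P(h_*)=h_*$. On $\mathcal F$, we have $\|\mathcal S\|\le\Lambda^{\frac{2(1-s)}{p+1}}<1$.

We claim that $\mathcal P'(h_*)-\mathcal S$ is compact. It suffices to treat the operator
\[
w\mapsto\int_{-1}^{-\Lambda^2}\ee^{\ii(t-t')\Delta}f'(u_*)w\,dt',\qquad t\in[-\Lambda^2,0].
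\]
Up to an error of arbitrarily small norm, we may restrict the integral to $t'\le-\Lambda^2-c$, and replace $f'(u_*)$ by bounded coefficients supported in a ball. For $t\ge c$, $\ee^{\ii t\Delta}$ is the Fourier transform composed with quadratic phases and a dilation. The Fourier transform maps $L^2$ functions supported in a fixed ball boundedly into $H^1$. The embedding $H^1_{\rm rad}\subset L^{p+1}$ is compact since $d\ge2$. So the integrand is a norm continuous family of compact operators, and the claim follows.

Outside the disc of radius $\|\mathcal S\|$, the spectrum of $\mathcal P'(h_*)$ therefore consists of isolated eigenvalues of finite multiplicity. Choose $\varrho\in(\|\mathcal S\|,1)$ such that the circle of radius $\varrho$ avoids them. Let $\pi_s,\pi_u$ be the spectral projections for the inside and the outside of this circle. The space $\pi_u\mathcal F$ has finite dimension. The strong stable manifold theorem \cite[Section 5]{HPS} gives a Lipschitz map $\psi$ from a neighborhood of $0$ in $\pi_s\mathcal F$ to $\pi_u\mathcal F$, with $\psi(0)=0$, such that
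\begin{equation}\label{graph}
\pi_u(h-h_*)=\psi(\pi_s(h-h_*))\quad\Longrightarrow\quad\|\mathcal P^j(h)-h_*\|\le C\varrho^j\ \text{ for all }j\ge0 .
\end{equation}
Since $\mathcal D$ is dense, there is a linear map $\iota:\pi_u\mathcal F\to\mathcal D$ with $\pi_u\iota=I$ and $\|\pi_s\iota\|$ as small as we wish. Take $h_0\in\mathcal D$ close to $h_*$. The contraction principle gives a small $e\in\pi_u\mathcal F$ such that $h=h_0+\iota e\in\mathcal D$ satisfies the condition in \eqref{graph}.

Let $u$ be the $H^1$ solution with $u(-1)=h(-1)$. By the conservation laws, it exists as long as its $L^{p+1}$ norm stays bounded. By uniqueness and induction, $\mathcal S^ju$ coincides on $[-1,-\Lambda^2]$ with the solution of \eqref{duh} associated with $\mathcal P^j(h)$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Property 1 has already been observed. Since $\delta$ can be taken arbitrarily small, properties 3 and 4 follow from \eqref{par}, Lemma~\ref{le:bumps} and $\|\phi\|_{\cX^1}\le s^c$, by a diagonal argument.

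\emph{Energy.} We have $E(\mathcal S^ju)=\Lambda^{2(1-s)j}E(u)\to0$. By Proposition~\ref{pr:H1} and weak lower semicontinuity, $u_*(t)\in\dot H^1$ and $E(u_*(t))\le0$.

Let $t<\bar t<0$, and approximate $u_*(\bar t)$ in $\dot H^1\cap L^{p+1}$ by $H^1$ data. Since $\|\ee^{\ii t'\Delta}g-g\|_{H^1}\le C(1+|t'|^{1/2})\|\nabla g\|_{L^2}$, the free waves converge in $\mathcal C([t,\bar t];L^{p+1})$. By continuity for \eqref{duh}, the corresponding solutions converge to $u_*$ in the same space. Hence $E(u_*(t))\le E(u_*(\bar t))$. For $\bar t=\Lambda^2t$, this reads
\[
E(u_*(t))\le\Lambda^{-2(1-s)}E(u_*(t)),
\]
so $E(u_*(t))=0$. In particular $\|\nabla u_*(t)\|_{L^2}$ is continuous, and $u_*$ is continuous in $\dot H^1$.

\emph{Property 2.} Being radial, $\Phi$ is continuous for $r>0$. Since $\|\phi\|_{\cX^1}\le s^c$, there are radii $r_0\in(1,2)$ and $r_1\in(R,R+1)$ at which the loop $\theta\mapsto\Phi(\theta,r)$ avoids $0$ and has winding number $0$ and $1$ respectively. So $\Phi$ vanishes at some point with $r_0<r<r_1$.

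Suppose that property 2 fails. A non zero function in $L^{p+1}$ is radial about at most one point. So, after changing $\rho_0$ and $L$, we may assume that
\[
|u_*(t,x)|=L(t)^{-\alpha}\rho_0(|x|/L(t)),\qquad\rho_0(1)=0,\qquad\rho_0\not\equiv0\ \text{ on }(0,1).
\]
The function $L$ is determined by $\|u_*(t)\|_{L^{p+1}}$, so it is continuous, and it is not constant on $J=[-1,-\Lambda^2]$. The mass in $\{|x|<L(t)\}$ equals $c_1L(t)^{2s}$ with $c_1>0$.

Let $h>0$ be small. Let $[t',t'']\subset J$ be such that $|L(t)-L(t')|\le h$ on $[t',t'']$, with equality at $t''$. On the shell $||x|-L(t')|\le h$, we have $|u_*(t)|^2=o(h)$ uniformly as $h\to0$, because $u_*(t)$ vanishes in the shell and $u_*(J)$ is compact in $\dot H^1$. Let $\psi$ be the radial function which equals $1$ inside the shell and $0$ outside, and is affine in $|x|$ across it. The local mass identity
\[
\frac d{dt}\int\psi|u_*|^2=2\,\Im\int\bar u_*\nabla u_*\cdot\nabla\psi
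\]
gives $ch\le o(h^2)+o(1)(t''-t')$. But $J$ contains at least $c/h$ consecutive intervals of this kind. Summing over them and letting $h\to0$, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $u$ be given by Proposition~\ref{pr:H1}. Since $E(\mathcal S^ju)\to0=E(u_*)$, the norms $\|\nabla\mathcal S^ju(t)\|_{L^2}$ converge to $\|\nabla u_*(t)\|_{L^2}$, uniformly on $[-1,-\Lambda^2]$. Together with weak convergence, this gives $\mathcal S^ju\to u_*$ in $\mathcal C([-1,-\Lambda^2];\dot H^1)$. The two estimates follow by scaling.

Suppose that $L(t)^\alpha|u(t,x(t)+L(t)\,\cdot)|\to\rho_0\ne0$ in $L^{p+1}$. Fix $t<0$, and set $L_j=\Lambda^{-j}L(\Lambda^{2j}t)$ and $x_j=\Lambda^{-j}x(\Lambda^{2j}t)$. In $L^{p+1}$,
\[
L_j^\alpha|\mathcal S^ju(t,x_j+L_j\,\cdot)|\to\rho_0,\qquad|\mathcal S^ju(t)|\to|u_*(t)|\ne0 .
\]
Comparing the norms shows that $L_j$ converges in $(0,\infty)$, and then $x_j$ is bounded. So $|u_*(t)|$ is a rescaled translate of $\rho_0$ for every $t<0$. This contradicts property 2 of Theorem~\ref{th1}.
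\end{proof}

\begin{thebibliography}{99}

\bibitem{AMN} Ambrosetti, A.; Malchiodi, A.; Ni, W.-M., Singularly perturbed elliptic equations with symmetry: existence of solutions concentrating on spheres, I, \emph{Comm. Math. Phys.} \textbf{235} (2003), 427--466.

\bibitem{BMR} Bahri, Y.; Martel, Y.; Rapha\"el, P., Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations, \emph{Ann. Henri Poincar\'e} \textbf{22} (2021), 1701--1749.

\bibitem{Budd} Budd, C. J., Asymptotics of multibump blow-up self-similar solutions of the nonlinear Schr\"odinger equation, \emph{SIAM J. Appl. Math.} \textbf{62} (2002), 801--830.

\bibitem{CIP} Cadiot, M.; Ionescu, A. D.; Palasek, S., Finite-time blow-up for the real-valued defocusing energy-supercritical NLW, arXiv:2610.06678.

\bibitem{Car} Carles, R., Nonlinear Schr\"odinger equations with repulsive harmonic potential and applications, \emph{SIAM J. Math. Anal.} \textbf{35} (2003), 823--843.

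\bibitem{Caz} Cazenave, T., \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.

\bibitem{CGNT} Chang, S.-M.; Gustafson, S.; Nakanishi, K.; Tsai, T.-P., Spectra of linearized operators for NLS solitary waves, \emph{SIAM J. Math. Anal.} \textbf{39} (2007/08), 1070--1111.

\bibitem{CK} Chapman, S. J.; Kavousanakis, M.; Charalampidis, E. G.; Kevrekidis, I. G.; Kevrekidis, P. G., Blowup of multi-peaked waveforms in the two-dimensional nonlinear Schr\"odinger model, arXiv:2607.25898.

\bibitem{DF} Dahne, J.; Figueras, J.-L., Self-similar singular solutions to the nonlinear Schr\"odinger and the complex Ginzburg--Landau equations, preprint, 2024.

\bibitem{DS} Donninger, R.; Sch\"orkhuber, B., Self-similar blowup for the cubic Schr\"odinger equation, arXiv:2406.16597.

\bibitem{FGW} Fibich, G.; Gavish, N.; Wang, X.-P., Singular ring solutions of critical and supercritical nonlinear Schr\"odinger equations, \emph{Physica D} \textbf{231} (2007), 55--86.

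\bibitem{GK} Giga, Y.; Kohn, R. V., Asymptotically self-similar blow-up of semilinear heat equations, \emph{Comm. Pure Appl. Math.} \textbf{38} (1985), 297--319.

\bibitem{GHW} Glogi\'c, I.; Hilditch, D.; Wallauch, D., Existence and stability of discretely self-similar blowup for a wave maps type equation, arXiv:2512.16623.

\bibitem{HPS} Hirsch, M. W.; Pugh, C. C.; Shub, M., \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{Kim} Kim, T., Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations, arXiv:2610.26111.

\bibitem{Li1} Li, Z., On stability of self-similar blowup for mass supercritical NLS, arXiv:2304.02078.

\bibitem{Li2} Li, Z., Mode stability for self-similar blowup of slightly supercritical NLS, I and II, arXiv:2507.11248 and arXiv:2507.11259.

\bibitem{MRS} Merle, F.; Rapha\"el, P.; Szeftel, J., Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations, \emph{Geom. Funct. Anal.} \textbf{20} (2010), 1028--1071.

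\bibitem{MRSring} Merle, F.; Rapha\"el, P.; Szeftel, J., On collapsing ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger equation, \emph{Duke Math. J.} \textbf{163} (2014), 369--431.

\bibitem{MZ} Merle, F.; Zaag, H., Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension, \emph{J. Funct. Anal.} \textbf{253} (2007), 43--121.

\bibitem{Olver} Olver, F. W. J., \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{RT} Reiterer, M.; Trubowitz, E., Choptuik's critical spacetime exists, \emph{Comm. Math. Phys.} \textbf{368} (2019), 143--186.

\bibitem{RK} Rottsch\"afer, V.; Kaper, T. J., Blowup in the nonlinear Schr\"odinger equation near critical dimension, \emph{J. Math. Anal. Appl.} \textbf{268} (2002), 517--549.

\bibitem{SS} Sulem, C.; Sulem, P.-L., \emph{The Nonlinear Schr\"odinger Equation. Self-Focusing and Wave Collapse}, Springer, 1999.

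\bibitem{We} Weinstein, M. I., Nonlinear Schr\"odinger equations and sharp interpolation estimates, \emph{Comm. Math. Phys.} \textbf{87} (1983), 567--576.

\end{thebibliography}
\end{document}
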